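\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\hk}{\mathfrak h}
\newcommand{\lk}{\mathfrak l}
\newcommand{\zk}{\mathfrak z}
\newcommand{\mk}{\mathfrak m}
\newcommand{\sk}{\mathfrak s}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Hs}{\mathsf H}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Id}{\operatorname{Id}}
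\newcommand{\Lt}{\otimes^{\mathbf L}}
\newcommand{\ep}{\varepsilon}

\title{Hochschild Cohomology and Deformations\\ of Simple Quotients of Enveloping Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every simple Dixmier algebra has unobstructed deformations. This applies to all simple quotients of enveloping algebras of semisimple Lie algebras and of classical Lie superalgebras. For a semisimple Lie algebra $\g$, each simple quotient of $U(\g)$ is parabolically induced from a rigid one, unique up to conjugacy, and we find its universal deformation. When the infinitesimal character is regular, we identify its Hochschild cohomology ring with the cohomology ring of a homogeneous space of the Langlands dual group.
\end{abstract}

\section*{Introduction}

All algebras are over $\CC$. We write $H^\ell(A)$ for the Hochschild cohomology of $A$ with coefficients in $A$. We fix a semisimple Lie algebra $\g$, with enveloping algebra $U$, Cartan subalgebra $\hk$ and Weyl group $W$.

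Each infinitesimal character $\lambda\in\hk^*/W$ belongs to exactly one maximal ideal $I_\lambda$ of $U$. The {\em simple quotients} of $U$ are the algebras
\[A_\lambda:=U/I_\lambda .\]
They range from matrix algebras to rings of twisted differential operators on the flag variety, and they include the quotients by Joseph ideals and unipotent ideals. More generally, a {\em Dixmier algebra} is an algebra $A$ with a homomorphism $U\to A$ that makes it a Harish-Chandra bimodule of finite length.

The Clifford--Weyl algebras $\Cc(n,2k)$, $k\geq1$, are simple Dixmier algebras. Musson, Pinczon and Ushirobira \cite{MPU} determined their cohomology and their deformations, with the help of the results of \cite{AFLS} on finite groups acting on Weyl algebras. The algebra $\Cc(2n+1,2k)$ has a single class in positive degree, lying in degree $2k$. For $k=1$ this class integrates to a universal deformation, whose parameter is read off from a Casimir operator.

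Which of these facts belong to Weyl algebras, and which to enveloping algebras? To decide, one has to know which $A_\lambda$ can be deformed, and what their deformations are. Soergel \cite{So96} computed the cohomology of the largest primitive quotients of $U$ with regular infinitesimal character. This gives the answer for generic $\lambda$. The case $\g=\mathfrak{sl}(2)$ is covered by \cite{FSS}. There one already finds $H^3(A_0)\neq0$, so Gerstenhaber's criterion of integrability does not suffice. Namikawa \cite{Na} and Losev \cite{Lo22} constructed universal Poisson deformations and universal filtered quantizations of symplectic singularities. Those theories require a normal commutative associated graded algebra, which a general $A_\lambda$ does not have.

The answer turns out to be uniform. There is never an obstruction, and all deformations of $A_\lambda$ come from parabolic induction.

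Here are the results in detail. Section~\ref{s1} collects the facts on Harish-Chandra bimodules that we use. In Section~\ref{s2} we show that such bimodules over a simple Dixmier algebra are semisimple, and projective on each side. In Section~\ref{s3} we deduce:

\medskip\noindent
{\bf Theorem 1.} {\it Let $A$ be a simple Dixmier algebra.
\begin{enumerate}\itemsep=0pt
\item $H^1(A)=0$, the dimension $d$ of $H^2(A)$ is finite, and the restriction map $H^3(A)\to H^3(\g,A)$ is injective.
\item The deformations of $A$ are unobstructed: $A$ has a universal deformation with base $\CC[[t_1,\dots,t_d]]$.
\end{enumerate}
This holds in particular for every simple quotient of the enveloping algebra of a semisimple Lie algebra or of a classical Lie superalgebra.}
\medskip

So such an algebra is rigid if and only if $H^2(A)=0$. The main step of the proof takes place in a derived category of equivariant bimodules. A class in the kernel of the restriction map would define an object whose tensor powers force $\Tor^U_{2n}(A,A)\neq0$ for all $n$, and this is impossible. The use of tensor powers is modelled on the proof by Etingof and Ostrik \cite{EO} that the unit of a finite tensor category has no self-extensions in characteristic zero.

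In Section~\ref{s4} we find the universal deformation of $A_\lambda$. For a Levi subalgebra $\lk\supset\hk$, let $\zk\subset\hk^*$ be the space of characters of $\lk$. Let $A^\lk_\lambda$ be the simple quotient of $U(\lk)$ with infinitesimal character $\lambda$, and $X(\lk,\lambda)$ the $U$-bimodule parabolically induced from it. We say that $A_\lambda$ is {\em induced from $\lk$} if $A_\lambda\simeq X(\lk,\lambda)$. Let $W_\lambda$ be the stabilizer of $\lambda$ in $W$.

\medskip\noindent
{\bf Theorem 2.} {\it Let $\lambda\in\hk^*$ be arbitrary.
\begin{enumerate}\itemsep=0pt
\item There is a Levi subalgebra $\lk\supset\hk$, unique up to $W_\lambda$, such that $A_\lambda$ is induced from $\lk$ and $A_\lambda^\lk$ is rigid. It satisfies $\dim\zk=\dim H^2(A_\lambda)$. The algebra $A_\lambda$ is rigid if and only if it is not induced from a proper Levi subalgebra.
\item The stabilizer $N$ of $\zk$ in $W_\lambda$ acts on $\zk$ as a reflection group, and the base of the universal deformation of $A_\lambda$ is $\CC[[\zk]]^N$. Over $\CC[[\zk]]$ this deformation becomes the family $X(\lk,\lambda+\nu)$, $\nu\in\zk$.
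\item Two deformations of $A_\lambda$ over the same base are equivalent if and only if the Casimir operators take the same values in them.
\end{enumerate}}
\medskip

This is an analogue, for all maximal ideals, of the description of nilpotent orbits and their covers by birational induction \cite{Lo22,LMM}.

Section~\ref{s5} deals with the whole cohomology ring. Let $G^\vee$ be the adjoint group with root system dual to that of $\g$, so that $\hk^*$ is its Cartan subalgebra. Let $G^\vee_{[\lambda]}$ be the connected centralizer of $\exp(2\pi i\lambda)$ in $G^\vee$. Its Weyl group is the integral Weyl group $W_{[\lambda]}$, generated by the reflections $s_\alpha$ with $\langle\lambda,\alpha^\vee\rangle\in\mathbb Z$. Let $C$ be the coinvariant algebra of $W$, generated by $\hk^*$ in degree $2$.

\medskip\noindent
{\bf Theorem 3.} {\it If $\lambda$ is regular, there are isomorphisms of graded algebras
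\[H^\bullet(A_\lambda)\simeq C^{W_{[\lambda]}}\simeq H^\bullet\big(G^\vee/G^\vee_{[\lambda]},\CC\big).\]
In particular the odd cohomology vanishes, and $A_\lambda$ is rigid if and only if the roots integral on $\lambda$ span $\hk^*$.}
\medskip

Soergel's theorem is the case $W_{[\lambda]}=1$, and we use it in the proof. Examples are given in Section~\ref{s6}. The class of degree $2k$ of \cite{MPU} is the fundamental class of the sphere $SO(2k+1)/SO(2k)$. The Joseph quotients in types $B_n$, $G_2$ and $F_4$ have the cohomology of $\mathbb{HP}^{n-1}$, of $S^6$ and of the octonionic plane.

For singular $\lambda$ we do not compute the cohomology beyond degree $2$, and we do not treat primitive quotients that are not simple. An Appendix states the facts from deformation theory that are needed.

\section{Harish-Chandra bimodules and Dixmier algebras}\label{s1}

This section recalls known results. Let $Z$ be the center of $U$, and $G$ the simply connected group with Lie algebra $\g$.

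\subsection{Harish-Chandra bimodules}

On a $U$-bimodule $X$, the Lie algebra $\g$ acts by commutators, with invariants $X^\g$ and coinvariants $X_\g$. We call $X$ {\em locally finite} if this action is locally finite, and {\em Harish-Chandra} if $X$ is also finitely generated. For a locally finite $\g$-module $V$, the bimodule $V\otimes U$ is free on each side, and $\Hom(V\otimes U,X)=\Hom_\g(V,X)$. These bimodules are therefore projective among locally finite ones.

\begin{enumerate}\itemsep=2pt
\item[(H1)] A Harish-Chandra bimodule is finitely generated on each side. It has finite length if and only if it is killed on one side by an ideal of finite codimension in $Z$. Its $\g$-multiplicities are then finite. On bimodules of finite length, the locally finite dual $X\mapsto X^\vee$ is an exact duality, which exchanges the two sides. See \cite{BG} and \cite[Chapter 6]{Ja}.

\item[(H2)] The associated variety $\Var(X)$ is the same on both sides, and $\Var(X\otimes_UX')\subset\Var(X)\cap\Var(X')$. If $X$ is simple, its two annihilators are primitive ideals with associated variety $\Var(X)$, and this is the closure of a nilpotent orbit \cite{Ja,Jo85}.

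\item[(H3)] Let $O$ be a nilpotent orbit, $\mathcal W$ its finite $W$-algebra and $G(e)$ the reductive centralizer of $e\in O$. There is an exact tensor functor $X\mapsto X_\dagger$ from Harish-Chandra bimodules to $G(e)$-equivariant $\mathcal W$-bimodules. Suppose $\Var(X)\subset\overline O$. Then $X_\dagger$ is finite-dimensional, and is non-zero exactly when $\Var(X)=\overline O$. Moreover, every $G(e)$-stable sub-bimodule of $X_\dagger$ comes from a sub-bimodule of $X$. See \cite[Theorem 1.3.1 and Section 3.4]{Lo11}.
\end{enumerate}

We also use that $H^q(\g,X)=H^q(\g,\CC)\otimes X^\g$ for locally finite $X$. This vanishes for $q=1,2$ by Whitehead's lemmas.

\subsection{Simple quotients}\label{s12}

Let $\chi_\lambda:Z\to\CC$ be the character of the Verma module $M(\lambda)$ of highest weight $\lambda-\rho$, and let $\mk_\lambda$ be its kernel. The ideal $I_\lambda$ is the only maximal ideal containing $\mk_\lambda$ \cite[Section 8.5]{Di}. A bimodule generated by an invariant vector is a quotient of $U$. So $A_\lambda$ is the only simple Harish-Chandra bimodule with infinitesimal character $\lambda$ that has a non-zero invariant vector.

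The equivariant projection $\tau:A_\lambda\to A_\lambda^\g=\CC$ is a trace. The form $\tau(ab)$ is non-degenerate, because its kernel is a proper ideal. Thus $A_\lambda^\vee\simeq A_\lambda$.

\subsection{Dixmier algebras}

\begin{defn}[\cite{Vo}]
A {\em Dixmier algebra} is an algebra $A$ with a homomorphism $\pi:U\to A$ for which $A$ is a Harish-Chandra bimodule of finite length.
\end{defn}

\begin{ex}\label{super}
Let $\sk$ be a finite-dimensional Lie superalgebra which is classical, in the sense that $\sk_{\bar0}$ is reductive and acts semisimply on $\sk_{\bar1}$. Any simple quotient $A$ of $U(\sk)$ is a Dixmier algebra for $\g=[\sk_{\bar0},\sk_{\bar0}]$.

Indeed, a simple $A$-module is faithful, and it is finitely generated over $U(\sk_{\bar0})$. It has a simple $\sk_{\bar0}$-quotient $M$, so it embeds in the coinduced module $(\bigwedge\sk_{\bar1})^*\otimes M$. By \cite{Ko75}, that module is killed by an ideal of finite codimension in the center of $U(\sk_{\bar0})$. So this center has finite-dimensional image in $A$. Hence $A$ is finitely generated over $U$, and (H1) applies.
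\end{ex}

\section{Bimodules over a simple Dixmier algebra}\label{s2}

In this section and the next, $A$ is a simple Dixmier algebra. A bimodule over $(A,U)$, $(U,A)$ or $(A,A)$ is called Harish-Chandra if it is so over $U$. It then has finite length. We denote by $\Hc$ the category of Harish-Chandra $(A,A)$-bimodules.

\begin{lem}\label{proj}
Every $M\in\Hc$ is projective in the category of Harish-Chandra $(U,A)$-bimodules, and is a projective right $A$-module. The same holds with the sides exchanged.
\end{lem}

\begin{proof}
Let $Q$ be the Goldie quotient ring of $A$. We first note that a Harish-Chandra $(A,U)$-bimodule is torsion-free over $A$. Its torsion part is a sub-bimodule, finitely generated on the right. One regular element of $A$ kills all the generators, so the torsion part has a non-zero annihilator in $A$. Since $A$ is simple, it vanishes.

By symmetry, a regular element of $A$ acts injectively on the right of $M$, hence of $Q\otimes_AM$. The latter has finite length over $Q$, so this action is bijective. Thus $Q\otimes_AM$ is a right $Q$-module, and it is flat over $A$.

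Let $K$ be a Harish-Chandra $(A,U)$-bimodule. Resolving $K$ by bimodules $A\otimes V$ shows that $\Tor^A_1(M,K)$ is a Harish-Chandra $(A,U)$-bimodule. It is killed by $Q\otimes_A-$, so it is zero. Therefore
\begin{equation}\label{pair}
\Hom_{(U,A)}(M,K^\vee)=\big((M\otimes_AK)_\g\big)^*
\end{equation}
is an exact functor of $K$. By (H1), $M$ is a projective object. It is then a direct summand of some $V\otimes A$.
\end{proof}

For $A=A_\lambda$ the next statement follows at once from the lemma. The general case is close to \cite[Corollary 1.3.2]{Lo11}.

\begin{prop}\label{ss}
The category $\Hc$ is semisimple.
\end{prop}

\begin{proof}
Let $X\neq0$ be a $U$-sub-bimodule of an object of $\Hc$. Then $AXA$ is faithful on the left and finitely generated on the right. So $A$ embeds, as a left module, in a finite sum of copies of $AXA$, and $\Var(AXA)=\Var(A)$. Since $AXA$ is a quotient of $A\otimes_UX\otimes_UA$, we get $\Var(X)=\Var(A)$. Taking $X$ simple shows that $\Var(A)=\overline O$ for a nilpotent orbit $O$. We apply (H3) to this orbit. We have just seen that $X_\dagger\neq0$ for all $X$ as above.

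The radical of the finite-dimensional algebra $A_\dagger$ is $G(e)$-stable, so it equals $X_\dagger$ for some $X\subset A$. If $X\neq0$ then $AXA=A$, and the radical would generate $A_\dagger$ as an ideal. Hence $A_\dagger$ is semisimple.

Let $M'\subset M$ in $\Hc$. As $G(e)$ is reductive, the $A_\dagger$-bimodule $M'_\dagger$ has a $G(e)$-stable complement in $M_\dagger$. It has the form $X_\dagger=(AXA)_\dagger$ with $X\subset M$. The kernel and cokernel of $M'\oplus AXA\to M$ lie in $\Hc$ and are killed by $\dagger$, so they vanish.
\end{proof}

\begin{cor}\label{twosided}
Let $A=A_\lambda$. A Harish-Chandra $(A,U)$-bimodule killed on the right by $\mk_\lambda$ belongs to $\Hc$.
\end{cor}

\begin{proof}
By (H2), the right annihilator of a composition factor is a primitive ideal with the same associated variety as $I_\lambda$. It is contained in $I_\lambda$. A proper quotient of a prime Noetherian algebra has smaller Gelfand--Kirillov dimension, so the two ideals are equal. The composition factors thus lie in $\Hc$. By Lemma~\ref{proj}, the bimodule is their direct sum.
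\end{proof}

\section{Cohomology of simple Dixmier algebras in low degrees}\label{s3}

The homology of a complex $X$ is written $\Hs_iX$, with $\Hs_i(X[1])=\Hs_{i-1}X$.

\subsection{Equivariant derived bimodules}

Choose a surjective quasi-isomorphism $R\to A$ of dg algebras, compatible with $\pi$, where $R$ is a tensor algebra over $U$ on bimodules $V\otimes U$ placed in degrees $\geq0$. To construct it, start with $T_U(A\otimes U)\to A$ and adjoin generators degree by degree to kill the homology of the kernel. All terms of $R$ have the form $V\otimes U$.

Let $\Dc$ be the derived category of those dg $R$-bimodules which are locally finite over $U$. For a finite-dimensional $\g$-module $V$, put $F_V=R\otimes_U(V\otimes U)\otimes_UR$. Then
\begin{equation}\label{free}
\Hom_\Dc(F_V[i],X)=\Hom_\g(V,\Hs_iX).
\end{equation}
The $F_V$ are compact generators. As for ordinary dg modules \cite{Ke}, every object has a semifree resolution built from their shifts. The $F_V$ are semifree over $R$ on each side, so these resolutions define a derived tensor product over $R$. We denote it by $\otimes$. Its unit is $R\simeq A$.

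Since $R$ lies in degrees $\geq0$, the usual truncations give a $t$-structure on $\Dc$. Its heart consists of the locally finite $A$-bimodules, which are unions of objects of $\Hc$. By Section~\ref{s2} they are semisimple, and projective on each side. It follows that
\begin{gather}
\Hom_\Dc(M,M'[1])=0\qquad\text{for } M,M'\in\Hc,\label{ext1}\\
\Hs_n(X\otimes X')=\bigoplus_{i+j=n}\Hs_iX\otimes_A\Hs_jX'\qquad\text{for } X,X'\in\Dc.\label{kun}
\end{gather}

\begin{lem}\label{P}
There is $P\in\Dc$ with $\Hs_0P=A$ such that taking homology gives a bijection
\[\Hom_\Dc(P[i],X)\simeq h_i(X):=\Hom_{(A,A)}(A,\Hs_iX)\]
for all $X$ and $i$. The bimodules $T_i:=\Hs_iP$ lie in $\Hc$, and vanish unless $0\leq i\leq\dim\g$.
\end{lem}

\begin{proof}
The homology of $F_\CC=R\otimes_UR$ is $\Tor^U_\bullet(A,A)$, which lies in degrees between $0$ and $\dim\g$. By \eqref{free},
\[\Hom_\Dc(F_\CC,X)=(\Hs_0X)^\g=\Hom_{(A,A)}(A\otimes_UA,\Hs_0X).\]
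In particular, $F_\CC$ and $A\otimes_UA$ have the same endomorphism ring. By Proposition~\ref{ss}, the product $A\otimes_UA\to A$ splits, and this gives an idempotent endomorphism of $F_\CC$. Idempotents split in $\Dc$, since it has countable sums \cite{Ne}. Take for $P$ the image.
\end{proof}

We have a triangle $P'\to P\xrightarrow{\ p\ }A\to P'[1]$, where $P'=\tau_{\geq1}P$. It gives
\begin{equation}\label{ext2}
\Hom_\Dc(A,A[2])=\Hom_\Dc(P',A[1])=\Hom_\Hc(T_1,A).
\end{equation}

\subsection{Vanishing in degree three}

\begin{lem}[Vanishing Lemma]\label{van}
$\Hom_\Dc(A,A[3])=0$.
\end{lem}

\begin{proof}
Suppose that $\xi:A\to A[3]$ is non-zero, and form a triangle
\[A[2]\to X\to A\xrightarrow{\ \xi\ }A[3].\]
The homology of $X$ is $A$ in degrees $0$ and $2$, and zero elsewhere. Let $a:P\to X$ induce the identity on $\Hs_0$.

We claim that $\Hs_2(a)\neq0$. The restriction of $a$ to $P'$ lifts to a morphism $f:P'\to A[2]$. If $\Hs_2(a)=0$, then $f$ vanishes on $\tau_{\geq2}P$. So $f$ factors through a morphism $T_1[1]\to A[2]$, which is zero by \eqref{ext1}. Then $a$ factors through $p$, the map $X\to A$ has a section, and $\xi=0$. This proves the claim.

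As $A$ is a simple object and $\Hc$ is semisimple, $\Hs_2(a):T_2\to A$ has a section $x\in h_2(P)$. Regard $x$ as a morphism $P[2]\to P$. Composition with its shifts defines an operator
\[D:h_i(Y)\to h_{i+2}(Y),\]
natural in $Y\in\Dc$. The operator $D^n$ is given by an element of $h_{2n}(P)$, so
\begin{equation}\label{nilp}
D^n=0\qquad\text{if } 2n>\dim\g .
\end{equation}

For $u\in h_i(Y)$ and $v\in h_j(Y')$, formula \eqref{kun} defines $u\otimes v\in h_{i+j}(Y\otimes Y')$. We show that
\begin{equation}\label{leib}
D(u\otimes v)=Du\otimes v+u\otimes Dv
\end{equation}
when $Y$ and $Y'$ have no homology in odd degrees. Consider first $1\otimes1\in h_0(P\otimes P)$. Then $D(1\otimes1)$ is a map from $A$ to
\[\Hs_2(P\otimes P)=(T_2\otimes_AT_0)\oplus(T_1\otimes_AT_1)\oplus(T_0\otimes_AT_2).\]
Naturality for $\Id\otimes p$ and $p\otimes\Id$ shows that its outer components are $x\otimes1$ and $1\otimes x$. Now view $u$ and $v$ as morphisms $P[i]\to Y$ and $P[j]\to Y'$, with $i$ and $j$ even, and use naturality for their tensor product. The outer components give the right side of \eqref{leib}. The middle one is sent to $\Hs_{i+1}Y\otimes_A\Hs_{j+1}Y'=0$.

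By the choice of $x$, the element $b=Da$ is an isomorphism $A\to\Hs_2X$. Also $Db=0$, since $\Hs_4X=0$. So \eqref{leib} gives
\[D^n(a^{\otimes n})=n!\,b^{\otimes n}\neq0\quad\text{in } h_{2n}(X^{\otimes n})\]
for every $n$. This contradicts \eqref{nilp}.
\end{proof}

\subsection{Proof of Theorem 1}

We identify the Hochschild cohomology $H^q(U,A)$ with $H^q(\g,A)$.

\begin{prop}\label{low}
One has $H^1(A)=0$ and $H^2(A)\simeq\Hom_\Hc(T_1,A)$. The map $\pi^*:H^3(A)\to H^3(\g,A)$ is injective.
\end{prop}

\begin{proof}
The derived category of all dg $R$-bimodules is equivalent to the derived category of all $A$-bimodules. The forgetful functor from $\Dc$ to this category preserves sums. By Brown representability \cite{Ne} it has a right adjoint $\Gamma$. Thus
\[H^q(A)=\Hom_\Dc(A,\Gamma A[q]).\]
Since $R$ is flat over $U$ on each side, \eqref{free} gives
\[\Hom_\g(V,\Hs_{-q}\Gamma A)=\Ext^q_{U\otimes U^{\rm op}}(V\otimes U,A)=H^q(\g,V^*\otimes A).\]
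By Whitehead's lemmas, the cone $K$ of the unit $A\to\Gamma A$ has homology only in degrees $\leq-3$. Hence $H^q(A)=\Hom_\Dc(A,A[q])$ for $q\leq2$. The first two claims now follow from \eqref{ext1} and \eqref{ext2}.

In degree $3$ we get an exact sequence
\[\Hom_\Dc(A,A[3])\to H^3(A)\to\Hom_\Dc(A,K[3])=\Hom_{(A,A)}(A,\Hs_{-3}\Gamma A).\]
Its first term is zero by Lemma~\ref{van}. Evaluation at $1$ embeds the last term in $(\Hs_{-3}\Gamma A)^\g=H^3(\g,A)$. The resulting injection is composition with the product $F_\CC\to A$, and this is $\pi^*$.
\end{proof}

\begin{prop}\label{unob}
Let $S'\to S$ be a surjection of local Artinian algebras. Every deformation of $A$ over $S$ lifts to $S'$.
\end{prop}

\begin{proof}
We may assume that the kernel is one-dimensional, spanned by $\ep$. Let $A_S$ be the deformation. Since $H^2(\g,A)=0$, the map $\pi$ lifts to a homomorphism $U\to A_S$. Lift this homomorphism to a linear map $\phi:U\to A\otimes S'$, and lift the product of $A_S$ to an $S'$-bilinear map $\star$. Write
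\[(a\star b)\star c-a\star(b\star c)=\ep\,\Omega(a,b,c),\qquad \phi(u)\star\phi(v)=\phi(uv)+\ep\,\beta(u,v).\]
The class of $\Omega$ in $H^3(A)$ is the obstruction to lifting $A_S$. Substituting $\phi(u),\phi(v),\phi(w)$ for $a,b,c$ gives $\pi^*\Omega=-d\beta$. By Proposition~\ref{low}, $\Omega$ is a coboundary.
\end{proof}

Propositions~\ref{low} and~\ref{unob}, together with (A1) of the Appendix and Example~\ref{super}, prove Theorem~1.

\section{Universal deformation formula of $A_\lambda$}\label{s4}

From now on $A=A_\lambda$ and $I=I_\lambda$. We denote by $\widehat S\simeq\CC[[t_1,\dots,t_d]]$ the base of the universal deformation. For a simple finite-dimensional $\g$-module $V$, let $m_V(\mu)$ be its multiplicity in $A_\mu$.

\subsection{Casimir operators}

Let $A_S$ be a deformation over a local Artinian algebra $S$. By (A2), the map $U\to A$ lifts to $\pi_S:U\to A_S$, uniquely up to an inner automorphism. The bimodule $A_S$ is an iterated extension of copies of $A$, so it is locally finite. Its isotypic components are direct summands over $S$. Hence $\Hom_\g(V,A_S)$ is free over $S$, of rank $m_V(\lambda)$.

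In particular $A_S^\g=S$. So $\pi_S$ restricts to a homomorphism $Z\to S$, which does not depend on the lift. It gives the {\em values of the Casimir operators} in $A_S$. For the universal deformation we obtain $\chi:\widehat Z\to\widehat S$, where $\widehat Z$ is the completion of $Z$ at $\mk_\lambda$.

\begin{lem}\label{cas}
The homomorphism $\chi$ is surjective.
\end{lem}

\begin{proof}
It suffices to show that $\chi$ is injective on tangent spaces. Let $S=\CC[\ep]/(\ep^2)$, and suppose that $\pi_S(\mk_\lambda)=0$. The restriction of $\pi_S$ to $I$ is a bimodule map $I\to\ep A$. It vanishes on $I^\g=\mk_\lambda$, so its image has no invariant vector. As $A$ is simple, the map is zero. So $\pi_S$ factors through $A$, and the deformation is trivial.
\end{proof}

This proves part 3 of Theorem~2.

\subsection{Parabolic induction}

Harish-Chandra bimodules are the Harish-Chandra modules of the complex group $G$, so normalized parabolic induction applies to them (see \cite{Du}). Let $L\subset G$ be a Levi subgroup with Lie algebra $\lk\supset\hk$, and fix a parabolic subgroup with Levi factor $L$. Induction is exact, can be done in stages, and commutes with contragredients.

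The bimodule $X(\lk,\mu)$ has finite length and infinitesimal character $\mu$. For $\nu\in\zk$, the compact picture identifies all the $X(\lk,\lambda+\nu)$ with the same $G$-module
\[\Ind_L^GA^\lk_\lambda=(\CC[G]\otimes A_\lambda^\lk)^L .\]
On this space the two actions of $U$ depend polynomially on $\nu$. Its invariants have dimension one, so $A_\lambda$ is a composition factor of $X(\lk,\lambda)$. Therefore $A_\lambda$ is induced from $\lk$ if and only if it is isomorphic to $\Ind_L^GA^\lk_\lambda$ as a $G$-module. In particular, the choice of the parabolic subgroup plays no role.

For $\lk\subset\lk'$, the multiplicities in $A_\lambda$, in $\Ind_{L'}^GA_\lambda^{\lk'}$ and in $\Ind_L^GA_\lambda^\lk$ are in increasing order. The functor $\Ind_{L'}^G$ kills no non-zero module. Hence
\begin{equation}\label{stages}
A_\lambda\text{ is induced from }\lk\iff A_\lambda\text{ is induced from }\lk'\text{ and }A_\lambda^{\lk'}\text{ is induced from }\lk .
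\end{equation}

The next lemma is known (compare \cite{SV}). We recall the short argument.

\begin{lem}\label{irr}
If every root integral on $\mu$ is a root of $\lk$, then $A_\mu$ is induced from $\lk$.
\end{lem}

\begin{proof}
Call a weight {\em dominant} if no positive coroot takes a negative integer value on it. For the appropriate choice of positive roots, a spherical principal series with dominant parameter is generated by its invariant vector \cite{Ko69,Du}. After conjugation by the Weyl group of $\lk$, the weight $\mu$ is dominant for $\lk$. By the hypothesis it is then dominant for $\g$.

So $A^\lk_\mu$ is a quotient of the principal series of $L$, and $X(\lk,\mu)$ is a quotient of that of $G$. Thus $X(\lk,\mu)$ is generated by its invariant vector. The same holds for its contragredient $X(\lk,-\mu)$, so every non-zero submodule of $X(\lk,\mu)$ contains the invariant vector. Hence $X(\lk,\mu)$ is simple.
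\end{proof}

Suppose that $A_\lambda$ is induced from $\lk$. Over an Artinian quotient $S$ of $\CC[[\zk]]$, the family $X(\lk,\lambda+\nu)$ is a free $S$-module. By Nakayama's lemma it is generated by its invariant vector. It is therefore a quotient algebra of $U\otimes S$, and a deformation of $A_\lambda$. Its Casimir values are $\chi_{\lambda+\nu}$.

In coordinates centered at $\lambda$ one has $\widehat Z=\CC[[\hk^*]]^{W_\lambda}$. We conclude that restriction to $\zk$ factors as
\begin{equation}\label{fact}
\CC[[\hk^*]]^{W_\lambda}\xrightarrow{\ \chi\ }\widehat S\longrightarrow\CC[[\zk]].
\end{equation}
The composite is a finite map, so $\dim\zk\leq d$.

\begin{prop}\label{exist}
The algebra $A_\lambda$ is induced from a Levi subalgebra with $\dim\zk=d$.
\end{prop}

\begin{proof}
Let $\mathfrak a$ be the kernel of $Z\to\widehat S$. It is a prime ideal contained in $\mk_\lambda$, and $\dim Z/\mathfrak a\geq d$ by Lemma~\ref{cas}. So there is an irreducible subvariety $\Sigma\subset\hk^*$ through $\lambda$, of dimension at least $d$, on which $\mathfrak a$ vanishes.

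For a simple finite-dimensional module $V$, with dual bases $(v_i)$ and $(v^i)$, consider the pairing
\[\Hom_\g(V^*,U)\times\Hom_\g(V,U)\to Z,\qquad(f,g)\mapsto\sum_if(v^i)g(v_i).\]
By Section~\ref{s12}, its composite with $\chi_\mu$ has rank $m_V(\mu)$. For any deformation $A_S$, its composite with $Z\to S$ factors through the module $\Hom_\g(V,A_S)$, which is free of rank $m_V(\lambda)$. So the minors of size $m_V(\lambda)+1$ lie in $\mathfrak a$, and
\begin{equation}\label{mult}
m_V(\mu)\leq m_V(\lambda)\qquad\text{for all }\mu\in\Sigma\text{ and all }V.
\end{equation}

The coroots which are constant on $\Sigma$ are those in a certain linear subspace. They are thus the coroots of a Levi subalgebra $\lk$, and $\Sigma\subset\lambda+\zk$. Hence $\dim\zk\geq d$.

The variety $\Sigma$ is not a countable union of proper closed subsets. So there is $\mu\in\Sigma$ on which no other coroot takes an integer value. By Lemma~\ref{irr}, $A_\mu\simeq\Ind_L^GA^\lk_\lambda$ as a $G$-module. By \eqref{mult}, the multiplicities in $X(\lk,\lambda)$ do not exceed those in its composition factor $A_\lambda$. So $X(\lk,\lambda)\simeq A_\lambda$, and \eqref{fact} gives $\dim\zk=d$.
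\end{proof}

\subsection{Proof of Theorem 2}

Take $\lk$ as in Proposition~\ref{exist}. Let $\Lambda$ be the image of $\CC[\hk^*]^{W_\lambda}$ in $\CC[\zk]$. By Lemma~\ref{cas} and \eqref{fact}, the completion of $\Lambda$ is a quotient of $\widehat S$. It has dimension $d$, so it equals $\widehat S$. As $\Lambda$ is graded, it is a polynomial ring.

An element of $W_\lambda$ that sends a general point of $\zk$ into $\zk$ belongs to $N$. So the finite extension $\Lambda\subset\CC[\zk]^N$ is birational, hence an equality. Thus $\widehat S=\CC[[\zk]]^N$, and $N$ acts as a reflection group by the Shephard--Todd theorem. This gives part 2.

Suppose that $A_\lambda$ is also induced from $\lk'$, with space of characters $\zk'$. An invariant which vanishes on $\zk$ is zero in $\widehat S$. By \eqref{fact} for $\lk'$, it vanishes on $\zk'$. So $\zk'\subset w\zk$, that is $\lk'\supset w\lk$, for some $w\in W_\lambda$. The conjugates $w\lk$ are therefore exactly the minimal Levi subalgebras from which $A_\lambda$ is induced.

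In particular, $A_\lambda$ is rigid if and only if it is not induced from a proper Levi subalgebra. Apply this criterion to $A_\lambda^{\lk'}$, which is a simple quotient of $U([\lk',\lk'])$. By \eqref{stages}, $A_\lambda^{\lk'}$ is rigid if and only if $\lk'$ is minimal. This gives part 1.\qed

\begin{ex}
For $\lambda=0$ the algebra $U/\mk_0U$ is simple, and it is induced from $\hk$. So $N=W$, and $A_0$ has $\dim\hk$ deformation parameters. For $\lambda=\rho$ one has $A_\rho=\CC$, which is rigid. Both weights are integral. So the criterion of rigidity in Theorem~3 does not extend to singular weights.
\end{ex}

\section{Cohomology of $A_\lambda$ for regular $\lambda$}\label{s5}

Let $\lambda$ be regular. We may assume that it is dominant. Put $B=U/\mk_\lambda U$ and $W'=W_{[\lambda]}$. Let $r'$ be the codimension of $(\hk^*)^{W'}$ in $\hk^*$.

\subsection{The algebra $B$ and the category $\Oc$}

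For $\nu\in\hk^*$, let $B_\nu$ be the quotient of $U\otimes\CC[\ep]/(\ep^2)$ defined by $\chi_{\lambda+\ep\nu}$. Since $U$ is free over $Z$, this is a deformation of $B$. Denote its class by $\kappa_\nu\in H^2(B)$. We need three known results.

\begin{enumerate}\itemsep=2pt
\item[(R1)] Localization identifies $H^\bullet(B)$ with the cohomology ring $C$ of the flag variety \cite{So96}. The deformation $B_\nu$ changes the twist of the sheaf of differential operators by $\ep\nu$, so $\kappa_\nu$ corresponds to the first Chern class of $\nu$, up to a fixed non-zero scalar. Thus $\nu\mapsto\kappa_\nu$ extends to an isomorphism $C\simeq H^\bullet(B)$.

\item[(R2)] The functor $-\otimes_BM(\lambda)$ is an equivalence from Harish-Chandra $(U,B)$-bimodules to the modules in the category $\Oc$ whose weights differ from $\lambda$ by integral weights. Its inverse $\mathcal L(M(\lambda),-)$ takes the locally finite linear maps from $M(\lambda)$ \cite[Theorem 5.9]{BG}. It sends $A$ to the simple quotient $L(\lambda)$ of $M(\lambda)$.

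\item[(R3)] The block of $L(\lambda)$ has simple objects $L(w\lambda)$, $w\in W'$. Among them only $L(\lambda)$ is killed by $I$, as one sees from the $\tau$-invariant \cite[Chapter 5]{Ja}. This block is equivalent to the principal block of a semisimple Lie algebra with Weyl group $W'$. The equivalence preserves dual Verma modules and sends $L(\lambda)$ to the trivial module \cite[Theorem 11]{So90}.
\end{enumerate}

In the principal block, the Yoneda algebra of the trivial module is the cohomology of the flag variety. Its extensions with dual Verma modules are given by Kostant's theorem on $\mathfrak n$-cohomology (see \cite[Chapter 6]{Hu}). So (R3) has two consequences. First, the algebra
\[C':=\Ext^\bullet_\Oc(L(\lambda),L(\lambda))\]
has dimension $|W'|$, and is generated by its part of degree $2$, which has dimension $r'$. Second, for $w\in W'$ and the dual Verma module $\nabla(w\lambda)$,
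\begin{equation}\label{kos}
\sum_i\dim\Ext^i_\Oc(L(\lambda),\nabla(w\lambda))=1 .
\end{equation}
Note also that, under (R2), every simple object of $\Hc$ other than $A$ lies outside the block of $L(\lambda)$.

\subsection{Comparison of $A$ and $B$}

Regard $A$ as an $(A,B)$-bimodule, and set
\[E=\Ext^\bullet_{A\otimes B^{\rm op}}(A,A).\]
The functor $A\Lt_B-$ gives an algebra homomorphism $\alpha:H^\bullet(B)\to E$. Restriction of the right action gives an algebra homomorphism $\gamma:H^\bullet(A)\to E$.

\begin{lem}\label{alpha}
The map $\alpha$ is an isomorphism.
\end{lem}

\begin{proof}
By adjunction, $\alpha$ is the map $H^\bullet(B,B)\to H^\bullet(B,A)$. So we must show that $H^\bullet(B,J)=0$, where $J$ is the kernel of $B\to A$. Note that $J^\g=0$. The Koszul complex over $Z$ gives $\Tor_q^U(B,B)=B\otimes\bigwedge^q(\mk_\lambda/\mk_\lambda^2)$. The change of rings spectral sequence therefore reads
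\[H^p(B,J)\otimes\textstyle\bigwedge^q(\mk_\lambda/\mk_\lambda^2)^*\ \Longrightarrow\ H^{p+q}(\g,J)=0 .\]
If $p$ were minimal with $H^p(B,J)\neq0$, the term in position $(p,0)$ would survive.
\end{proof}

We identify $E$ with $C$ by (R1) and Lemma~\ref{alpha}.

\begin{lem}\label{inv}
The image of $\gamma$ is contained in $C^{W'}$.
\end{lem}

\begin{proof}
Fix $w\in W'$. Let $Y$ be the $B$-bimodule dual to the principal series $\mathcal L(M(\lambda),\nabla(w\lambda))$. The bimodules $Y_i=\Tor^B_i(A,Y)$ lie in $\Hc$, by Corollary~\ref{twosided}.

Let $M\in\Hc$. By Lemma~\ref{proj}, $M\otimes_AY_i=\Tor_i^B(M,Y)$. Resolve $M$ by bimodules $V\otimes B$, and use \eqref{pair} over $A$ and over $B$. This gives
\[\Hom_\Hc(M,Y_i^\vee)=\big(\Tor_i^B(M,Y)_\g\big)^*=\Ext^i_\Oc\big(M\otimes_BM(\lambda),\nabla(w\lambda)\big).\]
For simple $M\not\simeq A$ the right side is zero. By \eqref{kos} and $A^\vee\simeq A$, there is an integer $m$ with
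\[A\Lt_BY\simeq A[m]\]
in the derived category of $(A,B)$-bimodules. So the functor $-\Lt_BY$ induces an algebra endomorphism $\Phi$ of $E=C$. There are no signs to consider, as $C$ is even.

A class $\xi\in H^\bullet(A)$ acts naturally on all complexes of $(A,B)$-bimodules, through the left side. This action commutes with $-\Lt_BY$. Hence $\Phi$ fixes $\gamma(\xi)$.

The $G$-module underlying a principal series depends only on the difference of its two parameters. So adding $\ep\nu$ to both $\lambda$ and $w\lambda$ gives a flat deformation. Since $\chi_{w\lambda+\ep\nu}=\chi_{\lambda+\ep w^{-1}\nu}$, the dual of this deformation is a flat lift of $Y$ to a $(B_\nu,B_{w^{-1}\nu})$-bimodule. By (A3),
\[\kappa_\nu\otimes\Id_Y=\Id_Y\otimes\,\kappa_{w^{-1}\nu}.\]
Applying $A\Lt_B-$, we find $\Phi(\nu)=w^{-1}\nu$. As $C$ is generated in degree $2$, $\Phi=w^{-1}$. So $w$ fixes the image of $\gamma$.
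\end{proof}

\subsection{Proof of Theorem 3}

The argument is of Leray--Hirsch type. Consider $X=A\Lt_BA$ in the derived category of all $A$-bimodules. By adjunction,
\[E^i=\Hom(X,A[i]),\]
and $\gamma$ is composition with the product $X\to\Hs_0X=A$.

Resolve $A$ by bimodules $V\otimes B$ and apply $-\otimes_BA$. We get a complex of projective Harish-Chandra $(U,A)$-bimodules, with homology $\Hs_iX\in\Hc$. By Lemma~\ref{proj} this complex splits. So (R2) gives
\[\Hom_\Hc(\Hs_iX,M)=\Ext^i_\Oc\big(L(\lambda),M\otimes_BM(\lambda)\big)\qquad\text{for } M\in\Hc .\]
Hence $\Hs_iX$ is a sum of copies of $A$, and $\Hom_\Hc(\Hs_iX,A)=C'^{\,i}$. In particular $\Hs_1X=0$.

Define $\delta:E\to C'$ by $\delta(f)=\Hs_i(f)$ for $f\in E^i$. Under the identification
\[\Ext^i_{B^{\rm op}}(A,A)=\Hom_{A^{\rm op}}(\Hs_iX,A),\]
the algebra $C'$ is the subalgebra of $\g$-invariants, and $\delta$ is the map that forgets the left action. So $\delta$ is an algebra homomorphism.

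The triangle $\tau_{\geq2}X\to X\to A$ shows that the kernel of $\delta$ in degree $2$ is $\gamma(H^2(A))$. By Lemma~\ref{inv}, this kernel has codimension at least $r'$ in $\hk^*$. So $\delta$ is onto in degree $2$, and therefore in all degrees.

Lift a homogeneous basis of $C'$ to $E$, taking $1$ in degree $0$. The lifts define a morphism
\[X\to\bigoplus_iA[i]\otimes(C'^{\,i})^*\]
which is bijective on homology. So $E\simeq H^\bullet(A)\otimes C'$ as vector spaces, and $\gamma$ is the inclusion of $H^\bullet(A)\otimes1$. Thus $\gamma$ is injective, and
\[\dim H^\bullet(A)=|W|/|W'|=\dim C^{W'} .\]
By Lemma~\ref{inv}, $\gamma$ is an isomorphism onto $C^{W'}$. Finally, $G^\vee_{[\lambda]}$ is a connected reductive subgroup of maximal rank with Weyl group $W'$. So $H^\bullet(G^\vee/G^\vee_{[\lambda]},\CC)\simeq C^{W'}$ by Borel's theorem \cite{Bo}.\qed

\begin{cor}
Let $\lambda$ be regular, and let $d_i$ and $d_i'$ be the degrees of $W$ and $W_{[\lambda]}$ acting on $\hk$. Then
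\[\sum_\ell\dim H^\ell(A_\lambda)\,t^\ell=\prod_i\frac{1-t^{2d_i}}{1-t^{2d_i'}} .\]
\end{cor}

\section{Clifford--Weyl algebras and Joseph quotients}\label{s6}

\begin{ex}
The even part of the Weyl algebra on $2k$ generators is the simple quotient of $U(\mathfrak{sp}(2k))$ with $\lambda=(k-\frac12,\dots,\frac32,\frac12)$. It is Morita equivalent to $\Cc(1,2k)$, and so to $\Cc(2n+1,2k)$ by the periodicity of \cite{MPU}. The integral coroots form a system of type $D_k$. Theorem~3 gives
\[H^\bullet(\Cc(2n+1,2k))\simeq H^\bullet\big(SO(2k+1)/SO(2k),\CC\big)=H^\bullet(S^{2k},\CC),\]
which recovers the dimensions found in \cite[Theorem 4]{MPU}.

The integral roots span $\hk^*$ unless $k=1$. For $k=1$, Theorem~2 gives $\lk=\hk$ and $N=1$. There is then one deformation parameter, the value of the Casimir operator of $\mathfrak{sl}(2)$. This accounts for the exceptional role of $\Cc(2n+1,2)$.
\end{ex}

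\begin{ex}
The Joseph ideal is maximal, and its infinitesimal character \cite{Jo76} is regular when $\g$ is simple and not simply laced. With Bourbaki's conventions, Theorem~3 gives the following cohomology rings.
\[
\begin{array}{c|c|c|c}
\g&\lambda&\text{type of }G^\vee_{[\lambda]}\subset G^\vee&H^\bullet(A_\lambda)\\ \hline
B_n\ (n\geq3)&(n-\frac32,\dots,\frac32,1,\frac12)&C_{n-1}\times C_1\subset C_n&H^\bullet(\mathbb{HP}^{n-1})\\[2pt]
C_n&(n-\frac12,\dots,\frac32,\frac12)&D_n\subset B_n&H^\bullet(S^{2n})\\[2pt]
G_2&\varpi_1+\frac13\varpi_2&A_2\subset G_2&H^\bullet(S^6)\\[2pt]
F_4&\frac12\varpi_1+\frac12\varpi_2+\varpi_3+\varpi_4&B_4\subset F_4&H^\bullet(\mathbb{OP}^2)
\end{array}
\]
For instance, the Joseph quotient of type $F_4$ has cohomology $\CC[x]/(x^3)$, with $x$ of degree $8$.
\end{ex}

\appendix
\section{Appendix}

We state here the standard facts used above \cite{Ge,Sc}. Let $S$ be a commutative local Artinian algebra with residue field $\CC$. A {\em deformation} of an algebra $A$ over $S$ is a flat $S$-algebra $A_S$ with an isomorphism $A_S\otimes_S\CC\simeq A$. An {\em equivalence} is an isomorphism inducing the identity of $A$. Deformations over a complete local algebra are limits of deformations over its Artinian quotients.

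\medskip\noindent
(A1) The deformations over $\CC[\ep]/(\ep^2)$ are classified by $H^2(A)$. The obstruction to lifting a deformation along a surjection with one-dimensional kernel is the class in $H^3(A)$ of the associator of any bilinear lift.

Suppose that $H^1(A)=0$ and that $d=\dim H^2(A)$ is finite. Every self-equivalence of a deformation is then inner, so it extends to any lift of the deformation. By Schlessinger's criterion there is a {\em universal deformation}, over a complete local algebra $\widehat S$. This means that equivalence classes of deformations over $S$ correspond bijectively to local homomorphisms $\widehat S\to S$. If all obstructions vanish, then $\widehat S\simeq\CC[[t_1,\dots,t_d]]$. The product on $A[[t_1,\dots,t_d]]$ is then a universal deformation formula in the sense of \cite[Appendix B]{MPU}.

\medskip\noindent
(A2) The obstructions to lifting a homomorphism $U\to A$ to $A_S$ lie in $H^2(U,A)$. If $H^1(U,A)=0$, two lifts differ by an inner automorphism of $A_S$.

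\medskip\noindent
(A3) Let $B'$ and $B''$ be deformations of an algebra $B$ over $\CC[\ep]/(\ep^2)$, with classes $\kappa'$ and $\kappa''$. View these classes as morphisms $B\to B[2]$ in the derived category of bimodules. For a $B$-bimodule $Y$, the class
\[\kappa'\otimes\Id_Y-\Id_Y\otimes\,\kappa''\in\Ext^2_{B\otimes B^{\rm op}}(Y,Y)\]
is the obstruction to lifting $Y$ to a $(B',B'')$-bimodule flat over $\CC[\ep]/(\ep^2)$. This is the usual obstruction to lifting a module, applied to the algebra $B\otimes B^{\rm op}$.

\end{document}
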